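\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ph}{\mathsf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Random quantum channels at all tensor powers]{Random quantum channels at all tensor powers: entropy estimates and maximal non-additivity of the classical capacity}
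\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random channel, Additivity problem, Classical capacity, Regularized minimum output entropy, Entanglement cost}

\begin{abstract}
We construct pairs of finite dimensional random channels whose outputs can be controlled for all tensor powers at once. Each of the two channels has classical capacity arbitrarily close to zero. Nevertheless, one use of their product transmits $(1-o(1))\log d$ qubits without error, where $d$ is the smaller output dimension. Hence the classical capacity is not additive, and the violation is asymptotically as large as $d$ permits. We also disprove the additivity of the regularized minimum output entropy and of the entanglement cost.
\end{abstract}

\maketitle

\section{Introduction}

Most counterexamples to additivity in quantum information theory have two parts. One shows that every output of a channel is highly mixed, and then that a product of two channels, applied to a Bell state, has an output which is less mixed than expected.

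Collins and Nechita \cite[Theorem 4.1]{CN} carried out the first part for Haar distributed channels, by confining all output spectra to an explicit polytope. For R\'enyi entropies of order $p>1$ they deduced, following Hayden and Winter \cite{HW}, violations of maximal size: asymptotically, the second channel adds nothing to the minimum output entropy. Their estimates give no violation at $p=1$, a case settled by Hastings \cite{Hastings}. The exact limiting set of spectra was later found in \cite{BCN12}, and it yields a violation of almost one bit at $p=1$ \cite{BCN16}. Counterexamples are now known at all orders \cite{LLNW}, and with unbounded gaps \cite{Wang,SG,ZCW}. At $p=1$, the gaps guaranteed in these last works are small fractions of the number of output qubits.

The quantities with an operational meaning are, however, the \emph{regularized} ones, first of all the classical capacity $C$. To bound them, one has to confine the outputs of $\Phi^{\otimes r}$ for every $r$, the channel $\Phi$ being fixed. Collins and Youn \cite{CY} obtained a regularized violation in an infinite dimensional commuting operator model. For finite dimensional channels, the question whether
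\[C(\Phi\otimes\Psi)=C(\Phi)+C(\Psi)\]
is recorded as open in \cite[Section 1]{Wang}.

In this paper we prove a confinement theorem valid for all tensor powers, for a new model of random channels. Our main results, Theorems \ref{thm:main} and \ref{thm:bell}, have the following consequence.

\begin{theorem}\label{thm:intro}
For every $\e>0$ there are quantum channels $\Phi$ and $\Psi$, of finite output dimensions $k$ and $d\geq 1/\e$, such that for all $r\geq1$ and all input states
\[H(\Phi^{\otimes r}(\rho))\geq r(\log k-\e),\qquad H(\Psi^{\otimes r}(\rho'))\geq r(\log d-\e),\]
whereas one use of $\Phi\otimes\Psi$ transmits at least $(1-\e)\log d$ qubits without error.
\end{theorem}

In particular $C(\Phi),C(\Psi)\leq\e$, while even the \emph{quantum} capacity of the product is at least $(1-\e)\log d$. This answers the question above, and it determines the size of the largest violation.

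\begin{theorem}\label{thm:capacity}
As $d\to\infty$,
\[\log d-O\big(\sqrt{\log d}\,\log\log d\big)\leq\sup\big[C(\Phi\otimes\Psi)-C(\Phi)-C(\Psi)\big]\leq\log d,\]
where the supremum is over all pairs of finite dimensional channels such that $\Psi$ has output dimension $d$.
\end{theorem}

The same channels violate the additivity of the entanglement cost, and of the regularized minimum output R\'enyi entropies on an interval $[0,p_0]$ with $p_0>1$. We also obtain, for each $t$, a channel whose Holevo information is almost zero over $t$ uses and arbitrarily large over $t+1$ uses.

Our two channels are noisy for different reasons, each stable under tensor powers, as in the superactivation of Smith and Yard \cite{SY}. The channel $\Phi$ obeys a purity estimate of the kind used in \cite{LWZG,SS}. The channel $\Psi$ is a variant of the retrocorrectable channels of \cite{BDSS}: it encrypts one part of its input with a key measured on another part. The key is produced by mutually unbiased bases followed by hashing, as in \cite{FHS}, with one seed reused over many blocks \cite{Zuckerman}. Its analysis borrows from privacy amplification \cite{RK} and from monogamy games \cite{TFKW}. What is new is the way these are combined. The key is secret against all side information that can be shared among many parties, and this includes the outputs of other copies of $\Psi$. On the other hand, there are so few key measurements that $\Phi$ can supply help for all of them simultaneously and still have negligible capacity.

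Section \ref{sec:weyl} collects facts on Weyl operators, and Section \ref{sec:channels} defines the model. The confinement theorem is proved in Section \ref{sec:confining}, and the counterexamples are derived in Section \ref{sec:cex}.

\section{A reminder on Weyl operators}\label{sec:weyl}

All systems are finite dimensional and logarithms are in base two. We write $\tau$ for the maximally mixed state, $H$ for the von Neumann entropy, $D(\cdot\Vert\cdot)$ for the relative entropy and $h$ for the binary entropy. Averages $\E_x$ over finite sets are uniform. We write $X\doteq Y$ if $X$ and $Y$ differ by a scalar of modulus one.

\subsection{Subspaces of the phase space}

The phase space of a system $A$ of $N$ qubits is $\Ph_A=\F_2^N\times\F_2^N$, with the form $\omega((a,c),(a',c'))=a\cdot c'+a'\cdot c$. The \emph{Weyl operators} $\sigma_{(a,c)}|x\rangle=(-1)^{c\cdot x}|x+a\rangle$ are real orthogonal matrices. They form an orthogonal basis of the matrix algebra, and
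\[\sigma_u\sigma_{u'}=(-1)^{\omega(u,u')}\sigma_{u'}\sigma_u\doteq\sigma_{u+u'}.\]
For a subspace $V\subset\Ph_A$, the self-adjoint channel
$\mathcal E_V(X)=\E_{x\in V^\perp}\,\sigma_xX\sigma_x^*$
fixes $\sigma_u$ if $u\in V$ and annihilates it otherwise.

For a subspace $W$, put $\rad W=W\cap W^\perp$ and let $n(W)$ be half the rank of $\omega$ on $W$. Thus $\dim W=2n(W)+\dim\rad W$, and $n$ is additive on orthogonal direct sums.

We use the monotonicity of the sandwiched R\'enyi divergences \cite{MDSFT} in the form
\begin{equation}\label{eq:sandwich}
D(\rho\Vert\rho')\leq\log\Tr\big[(\rho'^{-1/4}\rho\,\rho'^{-1/4})^2\big].
\end{equation}
Here $\rho$ is supported in the support of $\rho'$, on which the inverses are taken.

\begin{lemma}\label{lem:parseval}
Let $\rho$ be a state on $A\otimes R$, and for $u\in\Ph_A$ set
\[c(u)=\big\Vert\rho_R^{-1/4}\Tr_A(\sigma_u^*\rho)\rho_R^{-1/4}\big\Vert_2^2 .\]
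Then $c(0)=1$, and for all subspaces $V,W\subset\Ph_A$,
\[D\big((\mathcal E_V\otimes\id)(\rho)\,\Vert\,\tau\otimes\rho_R\big)\leq\log\sum_{u\in V}c(u),\qquad \E_{u\in W}\,c(u)\leq 2^{-n(W)}\dim R.\]
\end{lemma}

\begin{proof}
We have $c(0)=\Tr\rho_R=1$. The first inequality follows from \eqref{eq:sandwich} and the orthogonal expansion $(\mathcal E_V\otimes\id)(\rho)=2^{-N}\sum_{u\in V}\sigma_u\otimes\Tr_A(\sigma_u^*\rho)$.

For the second, write $W=W_0\oplus\rad W$ and $n=n(W)$. The $\sigma_u$ with $u\in W_0$ span a $*$-algebra of dimension $4^n$ with trivial center. Hence $A=A_1\otimes A_2$ with $\dim A_1=2^n$, and these operators form an orthogonal unitary basis on $A_1$. Fix $x\in\rad W$. Then $\sigma_x\doteq I\otimes U$ for a self-adjoint unitary $U$, and $Y=\Tr_{A_2}(U\rho)$ satisfies $-\rho_{A_1R}\leq Y\leq\rho_{A_1R}$. Let a tilde denote multiplication by $\rho_R^{-1/4}$ on both sides. Parseval's identity gives
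\[\E_{u\in W_0}\,c(u+x)=2^{-n}\Tr\tilde Y^2 .\]
The operators $\tilde\rho_{A_1R}\pm\tilde Y$ are positive, so their product has nonnegative trace. Using also $\rho_{A_1R}\leq I$, we get
\[\Tr\tilde Y^2\leq\Tr\tilde\rho_{A_1R}^2=\Tr\big[\rho_{A_1R}\,\rho_R^{-1/2}\rho_{A_1R}\rho_R^{-1/2}\big]\leq\Tr\big[\rho_R^{-1/2}\rho_{A_1R}\rho_R^{-1/2}\big]\leq\dim R.\]
It remains to average over $x$.
\end{proof}

\subsection{Mutually unbiased bases}\label{subsec:mub}

Let $\F$ be the field with $2^N$ elements and $\tr:\F\to\F_2$ its trace. A basis of $\F$ and its dual basis identify $\Ph_A$ with $\F\times\F$, the form becoming $\tr(ac'+a'c)$. For fixed $j\in\F$ the operators $\sigma_{(a,ja)}$ commute. By choosing self-adjoint multiples of them for $a$ in a basis and taking products, we obtain a representation $a\mapsto S^j_a\doteq\sigma_{(a,ja)}$ of the additive group of $\F$. Its spectral projections
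\begin{equation}\label{eq:mub}
P^j_z=2^{-N}\sum_{a\in\F}(-1)^{\tr(az)}S^j_a,\qquad z\in\F,
\end{equation}
have trace one, so $P^j_z=\proj{j,z}$ for an orthonormal basis, which we call \emph{basis $j$}. Two different lines $\{(a,ja)\}$ meet only at $0$. Therefore
\begin{equation}\label{eq:overlap}
|\langle j,z|j',z'\rangle|^2=\Tr P^j_zP^{j'}_{z'}=2^{-N}\qquad(j\neq j').
\end{equation}

\section{Quantum channels and their capacities}\label{sec:channels}

\subsection{Minimum output entropies and regularization}

Let $H^p(\rho)=\frac1{1-p}\log\Tr\rho^p$, with $H^1=H$ and $H^0=\log\operatorname{rank}$. This is non-increasing in $p$. For a channel $\Lambda$ with output dimension $k$, set
\[H^p_{\min}(\Lambda)=\min_\rho H^p(\Lambda(\rho)),\qquad H^p_{\reg}(\Lambda)=\lim_r\tfrac1rH^p_{\min}(\Lambda^{\otimes r})\leq H^p_{\min}(\Lambda).\]
We omit $p$ when $p=1$. The size of the output set is measured by its radius in relative entropy,
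\[\Delta(\Lambda)=\max_\rho D(\Lambda(\rho)\Vert\tau)=\log k-H_{\min}(\Lambda).\]
The Holevo information $\chi(\Lambda)$ is the supremum of $H(\sum_ip_i\Lambda(\rho_i))-\sum_ip_iH(\Lambda(\rho_i))$ over ensembles of states, which may be taken pure. Clearly $\chi\leq\Delta$. The classical capacity is $C(\Lambda)=\lim_r\frac1r\chi(\Lambda^{\otimes r})=\sup_r\frac1r\chi(\Lambda^{\otimes r})$ \cite{Holevo,SW}.

\subsection{The random model}\label{subsec:model}

Fix an integer $t\geq1$. Only Corollary \ref{cor:letters} needs $t>1$. Let $m$ be a large integer, $\F$ the field with $2^{4m}$ elements, and $\pi:\F\to\F_2^m$ a linear surjection. Choose $J\subset\F$ such that $|J|$ is the least power of two not smaller than $m^{10}$. Put
\[\V=J^{2m}\times\F,\qquad b=|\V|,\qquad\beta=\log b=O(m\log m),\]
\begin{equation}\label{eq:parameters}
\kappa=m^2,\qquad d=2^{\kappa+2\beta},\qquad g=\kappa-3\beta,\qquad q=\kappa-5t\beta .
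\end{equation}
We take $m$ so large that $|J|\leq2^m$, $q\geq1$ and $2^g\geq tb^2$.

\smallskip
\emph{The key measurements.} Let $K=K_1\otimes\cdots\otimes K_{2m}$, where each block has $4m$ qubits. For $v=(j_1,\dots,j_{2m},s)\in\V$, \emph{measurement $v$} measures each $K_i$ in basis $j_i$, obtaining $z_i\in\F$, and returns
\[y=(\pi(sz_1),\dots,\pi(sz_{2m}))\in\F_2^{2\kappa}.\]
Let $\Pi^v_y$ be its projections. For $w\in\F_2^{2\kappa}$ we have $w\cdot y=\sum_i\tr(a_iz_i)$, with $a_i\in\F$ depending linearly on $w$. By \eqref{eq:mub}, there is thus a linear map $L_v:\F_2^{2\kappa}\to\Ph_K$, with isotropic image, such that
\begin{equation}\label{eq:linear}
\sum_y(-1)^{w\cdot y}\,\Pi^v_y=\bigotimes_iS^{j_i}_{a_i}\doteq\sigma_{L_vw}.
\end{equation}

\smallskip
\emph{The channel $\Psi$.} Let $(T_v)_{v\in\V}$ be independent uniform elements of $GL_{2\kappa}(\F_2)$. They are sampled once and then fixed. Let
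\[A_0=K\otimes\bigotimes_{v\in\V}D_v,\]
where each $D_v$ has $\kappa$ qubits. The channel $\Psi_v$ acts on $A_0$ as follows. It performs measurement $v$ on $K$, with outcome $y$. It conjugates $D_v$ by $\sigma_x$, where $x$ is defined by $\omega(x,w)=(T_vw)\cdot y$ for all $w$. It outputs this register, renamed $B$, and discards everything else, including $y$. By \eqref{eq:linear},
\begin{equation}\label{eq:adjoint}
\Psi_v^*(\sigma_w)\doteq\sigma_{\iota_vw},
\end{equation}
where $\iota_vw\in\Ph_{A_0}$ has component $L_vT_vw$ on $K$, component $w$ on $D_v$, and is zero elsewhere.

The input of $\Psi$ is $A=A_0^{\otimes b}$, with factors indexed by $l\in\Z_b$. If $\rho_l$ is the marginal of $\rho$ on factor $l$, then
\begin{equation}\label{eq:psi}
\Psi(\rho)=\E_{l\in\Z_b,\,v\in\V}\ \proj{l,v}\otimes\Psi_v(\rho_l).
\end{equation}
The \emph{flag} $(l,v)$ is drawn anew at each use and is part of the output. The output dimension is $b^22^\kappa=d$.

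\smallskip
\emph{The channel $\Phi$.} Its input is $A'\otimes M$, where $A'$ is a copy of $A^{\otimes t}$ and $M$ has $q$ qubits. Let $\mathcal I=\{1,\dots,t\}\times\Z_b\times\V$. For $\alpha=(i,l,v)\in\mathcal I$, let $\iota_\alpha:\F_2^{2\kappa}\to\Ph_{A'}$ be the map $\iota_v$, placed in factor $l$ of the $i$-th copy of $A$.

Let $\LL$ be the field with $2^g$ elements. Choose distinct $\theta_\alpha\in\LL$ and define
\[\Theta:\LL^{\mathcal I}\to\LL^t,\qquad\Theta x=\sum_{\alpha}x_\alpha\,(1,\theta_\alpha,\dots,\theta_\alpha^{t-1}).\]
Any $t$ columns of this Vandermonde matrix are linearly independent. A flag $f$ of $\Phi$ is a family of arbitrary $\F_2$-linear maps
\[G_0:\Ph_M\to\LL^t,\qquad G_\alpha:\LL\to\F_2^{2\kappa}\quad(\alpha\in\mathcal I).\]
It determines a subspace of $\Ph_{A'}\oplus\Ph_M$,
\begin{equation}\label{eq:Vf}
V_f=\Big\{\Big(\sum_\alpha\iota_\alpha G_\alpha x_\alpha,\ e\Big):\ x\in\LL^{\mathcal I},\ e\in\Ph_M,\ \Theta x=G_0e\Big\}.
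\end{equation}
We set
\begin{equation}\label{eq:phi}
\Phi(\rho)=\E_f\ \proj f\otimes\mathcal E_{V_f}(\rho),
\end{equation}
and we denote by $k$ the output dimension of $\Phi$.

\subsection{Known bounds}

The following standard fact limits the size of any violation.

\begin{proposition}\label{prop:upper}
If $\Lambda,\Lambda'$ are channels and $\Lambda'$ has output dimension $d$, then
\[H_{\reg}(\Lambda\otimes\Lambda')\geq H_{\reg}(\Lambda),\qquad C(\Lambda\otimes\Lambda')\leq C(\Lambda)+\log d.\]
\end{proposition}

\begin{proof}
Every output of $\Lambda\otimes\Lambda'$ is an output of $\Lambda\otimes\id_d$, so we may take $\Lambda'=\id_d$. Let $\psi$ be a pure input, and let $\sum_i\lambda_i\psi_i$ be a decomposition of its first marginal into pure states. If $\Lambda^c$ is a complementary channel, concavity gives
\[H((\Lambda\otimes\id)(\psi))=H\Big(\sum_i\lambda_i\Lambda^c(\psi_i)\Big)\geq\sum_i\lambda_iH(\Lambda(\psi_i)).\]
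Hence $H_{\min}(\Lambda\otimes\id)\geq H_{\min}(\Lambda)$. Bounding the entropy of the average output by subadditivity, we also get $\chi(\Lambda\otimes\id)\leq\chi(\Lambda)+\log d$. Now apply both inequalities to tensor powers.
\end{proof}

We also need the Alicki--Fannes inequality in the form of \cite[Lemma 2]{Winter}: if two states on $B\otimes R$ satisfy $\frac12\norm{\rho-\rho'}_1\leq\e\leq1$, then
\begin{equation}\label{eq:afw}
|H(B|R)_\rho-H(B|R)_{\rho'}|\leq2\e\log\dim B+(1+\e)\,h\Big(\frac\e{1+\e}\Big).
\end{equation}
The right hand side does not depend on $R$.

\section{Confining the outputs of all tensor powers}\label{sec:confining}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Fix $t\geq1$, let $m$ be large enough, and put $\delta=5/m^2$. With probability at least $1-4t/b$ over the matrices $T_v$, the channels \eqref{eq:psi} and \eqref{eq:phi} satisfy, for all $r\geq1$ and all $0\leq r'<t$,
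\begin{align}
\Delta(\Psi^{\otimes r})&\leq r\delta,\label{eq:main-psi}\\
\Delta(\Phi^{\otimes r}\otimes\Psi^{\otimes r'})&\leq(r+r')\delta.\label{eq:main-phi}
\end{align}
\end{theorem}

By the Borel--Cantelli lemma, these bounds hold almost surely for all large $m$. The proof rests on four lemmas. The first two are uncertainty relations in which each measurement faces its own observer.

\begin{lemma}\label{lem:block}
Let $\rho$ be a state on $K_1\otimes\bigotimes_{j\in J}E_j$, where the $E_j$ are arbitrary systems. Let $\rho^{j,s}_{YE_j}$ be the joint state of $E_j$ and $Y=\pi(sz)$, where $z$ is the outcome of measuring $K_1$ in basis $j$. Then
\[\E_{j\in J,\,s\in\F}\big\Vert\rho^{j,s}_{YE_j}-\tau\otimes\rho_{E_j}\big\Vert_1\leq\sqrt{5/|J|}.\]
\end{lemma}

\begin{proof}
Put $\gamma_z(s,y)=\mathbf 1[\pi(sz)=y]-2^{-m}$, so that
\[\rho^{j,s}_{YE_j}-\tau\otimes\rho_{E_j}=\sum_y\proj y\otimes\sum_z\gamma_z(s,y)\Tr_{K_1}(P^j_z\rho_{K_1E_j}).\]
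For the block indexed by $y$, choose a self-adjoint contraction $X^j_{s,y}$ on $E_j$ which attains its trace norm. The average to be bounded is then $\Tr(\rho\,\E_j\Xi_j)$, where
\[\Xi_j=\sum_zP^j_z\otimes\xi^j_z,\qquad\xi^j_z=\E_s\sum_y\gamma_z(s,y)X^j_{s,y}.\]
These operators are self-adjoint, of norm at most $2$.

If $z\neq z'$, then $s(z-z')$ is uniform in $\F$. Hence
\[\E_s\sum_y\gamma_z(s,y)\gamma_{z'}(s,y)=\Pr_s[\pi(sz)=\pi(sz')]-2^{-m}=(1-2^{-m})\mathbf 1[z=z'].\]
By Bessel's inequality, every vector $\phi\in\bigotimes_jE_j$ therefore satisfies
\begin{equation}\label{eq:bessel}
\sum_z\Vert\xi^j_z\phi\Vert^2\leq\E_s\sum_y\Vert X^j_{s,y}\phi\Vert^2\leq2^m\Vert\phi\Vert^2 .
\end{equation}

Let $j\neq j'$, and take unit vectors $\psi=\sum_z|j,z\rangle\otimes\phi_z$ and $\psi'=\sum_{z'}|j',z'\rangle\otimes\phi'_{z'}$. The operators $\xi^j_z$ and $\xi^{j'}_{z'}$ act on different systems, so they commute. Using \eqref{eq:overlap} with $N=4m$, then the Cauchy--Schwarz inequality and \eqref{eq:bessel}, we get
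\begin{align*}
|\langle\psi,\Xi_j\Xi_{j'}\psi'\rangle|&\leq2^{-2m}\sum_{z,z'}\big|\langle\xi^{j'}_{z'}\phi_z,\ \xi^j_z\phi'_{z'}\rangle\big|\\
&\leq2^{-2m}\Big(\sum_{z,z'}\Vert\xi^{j'}_{z'}\phi_z\Vert^2\Big)^{1/2}\Big(\sum_{z,z'}\Vert\xi^j_z\phi'_{z'}\Vert^2\Big)^{1/2}\leq2^{-m}.
\end{align*}
Consequently $\norm{\E_j\Xi_j}^2\leq\E_{j,j'}\norm{\Xi_j\Xi_{j'}}\leq4/|J|+2^{-m}\leq5/|J|$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $\rho$ be a state on $K\otimes\bigotimes_{v\in\V}E_v$, and let $\rho^v_{YE_v}$ be the joint state of $E_v$ and the outcome $Y$ of measurement $v$. Then
\[\E_v\big\Vert\rho^v_{YE_v}-\tau\otimes\rho_{E_v}\big\Vert_1\leq2\sqrt5\,m^{-4}.\]
\end{lemma}

\begin{proof}
Write $Y=(Y_1,\dots,Y_{2m})$. Replacing the $Y_i$ by uniform variables one at a time, starting from the last, we bound the norm by
\[\sum_{i=1}^{2m}\big\Vert\rho^v_{Y_iY_{<i}E_v}-\tau\otimes\rho^v_{Y_{<i}E_v}\big\Vert_1 .\]
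Fix $i$ and all the indices $j_{i'}$ with $i'\neq i$. Measure $K_1,\dots,K_{i-1}$ in the corresponding bases. For $j\in J$, let $E'_j$ consist of a copy of the classical outcomes $z_1,\dots,z_{i-1}$, together with all the systems $E_v$ for which
\[v=(j_1,\dots,j_{i-1},j,j_{i+1},\dots,j_{2m},s'),\qquad s'\in\F.\]
The systems $E'_j$ are disjoint, and their joint state with $K_i$ depends neither on $j_i$ nor on $s$. For given $j_i$ and $s$, the pair $Y_{<i}E_v$ is the image of $E'_{j_i}$ under a channel. By Lemma \ref{lem:block}, the $i$-th term has average at most $\sqrt{5/|J|}\leq\sqrt5\,m^{-5}$ over $(j_i,s)$. Now average over the other indices and sum over $i$.
\end{proof}

The other two lemmas concern $\Phi$. For $S\subset\mathcal I$, let $W_S=\bigoplus_{\alpha\in S}\im\iota_\alpha$. The sum is direct, and has dimension $2\kappa|S|$, because each $\alpha$ has its own register $D_v$. The next lemma says that $\omega$ is close to nondegenerate on these spaces. It is the only place where the randomness of the $T_v$ is used.

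\begin{lemma}\label{lem:rank}
With probability at least $1-4t/b$,
\[Z:=\sum_{S\subset\mathcal I}2^{g|S|-n(W_S)}\leq3.\]
\end{lemma}

\begin{proof}
The $tb$ copies of $A_0$ have orthogonal phase spaces. Hence $Z=Z_0^{tb}$, where $Z_0$ is the same sum for one copy:
\[Z_0=\sum_{S\subset\V}2^{(g-\kappa)|S|}\,|\rad W_S|^{1/2},\qquad W_S=\bigoplus_{v\in S}\im\iota_v .\]
We claim that $\E|\rad W_S|\leq4^{|S|}$. Fix vectors $(w_v)_{v\in S}$ and put $\zeta=\sum_vL_vT_vw_v$. If $\sum_v\iota_vw_v\in\rad W_S$, then the following linear forms on $\F_2^{2\kappa}$ agree for every $v\in S$:
\begin{equation}\label{eq:radical}
\omega(\zeta,L_vT_v\,\cdot\,)=\omega(w_v,\,\cdot\,).
\end{equation}
Condition on all the vectors $T_vw_v$. This fixes $\zeta$ and leaves the $T_v$ independent. Suppose that $w_v\neq0$. The conditional law of $T_v$ is invariant under right multiplication by the stabilizer of $w_v$. This group acts transitively on the $2^{2\kappa-1}-1$ nonzero linear forms vanishing at $w_v$, and $\omega(w_v,\cdot)$ is one of them. So \eqref{eq:radical} has conditional probability at most $1/(2^{2\kappa-1}-1)$. Summing over $(w_v)$, we obtain the claim:
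\[\E|\rad W_S|\leq\Big(1+\frac{2^{2\kappa}-1}{2^{2\kappa-1}-1}\Big)^{|S|}\leq4^{|S|}.\]
Since $2^{g-\kappa}=b^{-3}$, Jensen's inequality gives $\E Z_0\leq(1+2b^{-3})^b\leq1+4b^{-2}$. As $Z_0\geq1$, Markov's inequality shows that $Z_0\leq1+1/(tb)$ with probability at least $1-4t/b$. In that case $Z\leq3$.
\end{proof}

\begin{lemma}\label{lem:phi}
Let $\eta=2^{q-gt}Z$. For every $r\geq1$, every system $R$ and every state $\rho$ on $(A'\otimes M)^{\otimes r}\otimes R$,
\[D\big((\Phi^{\otimes r}\otimes\id)(\rho)\,\Vert\,\tau\otimes\rho_R\big)\leq r\log(1+\eta\dim R).\]
\end{lemma}

\begin{proof}
Define a measure on $\Ph_{A'}\oplus\Ph_M$ by $\mu(u)=\Pr_f[u\in V_f]$. Let $\nu_S$ be the uniform probability on $W_S\oplus\Ph_M$, and $\delta_0$ the unit mass at $0$. We first show that
\begin{equation}\label{eq:mu}
\mu\leq\delta_0+\sum_{S\subset\mathcal I}a_S\nu_S,\qquad a_S=2^{2q+g(|S|-t)}.
\end{equation}
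We bound $\mu(u)$ by the expected number of pairs $(x,e)$ which represent $u$ in \eqref{eq:Vf}. The pair $(0,0)$ contributes $\delta_0$. Fix $S$ and $e$, and count the $x$ with support exactly $S$ such that $(x,e)\neq(0,0)$ and $\Theta x=G_0e$. The expected count is at most $2^{g(|S|-t)}$. If $e\neq0$, this holds because $G_0e$ is uniform in $\LL^t$. If $e=0$, there is no such $x$ when $|S|\leq t$, and otherwise they lie in an $\LL$-space of dimension $|S|-t$. For each $x$ with support $S$, the vector $\sum_\alpha\iota_\alpha G_\alpha x_\alpha$ is uniform in $W_S$ and independent of $G_0$. Summing over the $2^{2q}$ values of $e$ proves \eqref{eq:mu}.

Let $c$ be the function associated with $\rho$ in Lemma \ref{lem:parseval}. The flags $f_1,\dots,f_r$ are uniform and independent. By that lemma and Jensen's inequality, the relative entropy is at most
\[\E_{f_1,\dots,f_r}\log\sum_{u\in V_{f_1}\oplus\cdots\oplus V_{f_r}}c(u)\leq\log\int c\,d\mu^{\otimes r}.\]
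Insert \eqref{eq:mu} and expand the tensor power. The term $\delta_0^{\otimes r}$ contributes $1$. Every other term is a multiple of the uniform probability on an orthogonal direct sum of spaces $W_S\oplus\Ph_M$, to which the second inequality of Lemma \ref{lem:parseval} applies. Since $n(W_S\oplus\Ph_M)=n(W_S)+q$ and $\sum_Sa_S2^{-n(W_S)-q}=\eta$, we get
\[\int c\,d\mu^{\otimes r}\leq1+\big((1+\eta)^r-1\big)\dim R\leq(1+\eta\dim R)^r.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin by observing that $\Psi$ can be broadcast to $b$ receivers, indexed by $a\in\Z_b$. Draw $l\in\Z_b$ and $v_a\in\V$ uniformly and independently. Give receiver $a$ the flag $(l+a,v_a)$ and the result of applying $\Psi_{v_a}$ to factor $l+a$. Different receivers use different factors, so this defines a channel, and each of its $b$ marginals is $\Psi$.

Take any input of $\Psi^{\otimes r}$, and call the outputs $O_1,\dots,O_r$. Fix $i$ and put $R=O_1\cdots O_{i-1}$. Apply the broadcast channel to the first $i-1$ inputs, and relabel the receivers by the elements of $\V$. This gives a state on $A\otimes\bigotimes_vR_v$, where $A$ is the $i$-th input, all of whose marginals on $AR_v$ equal $\rho_{AR}$.

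Fix a factor $l$ of $A$, and apply Lemma \ref{lem:key} to it with $E_v=D_v\otimes R_v$. We obtain
\[\E_v\big\Vert\rho^v_{YD_vR}-\tau\otimes\rho_{D_vR}\big\Vert_1\leq2\sqrt5\,m^{-4}.\]
Now apply the Weyl operator prescribed by $Y$ to $D_v$, and discard $Y$. The first state becomes the joint state of $R$ and the output $B$ of $\Psi_v$. The second becomes $\tau\otimes\rho_R$, since $y\mapsto x$ is a bijection. We average over $l$ and use \eqref{eq:afw} with $\e=\sqrt5\,m^{-4}$, including the flag in the conditioning system. For large $m$,
\[H(B|l,v,R)\geq\kappa-2\sqrt5\,m^{-2}-O(m^{-4}\log m)\geq\kappa-\delta .\]
The flag $(l,v)$ is uniform and independent of $R$, so $H(O_i|O_1\cdots O_{i-1})\geq2\beta+\kappa-\delta=\log d-\delta$. Summing over $i$ proves \eqref{eq:main-psi}, for every choice of the $T_v$.

Assume next that $Z\leq3$. By \eqref{eq:parameters},
\[d^{t-1}\eta\leq3\cdot2^{(t-1)(\kappa+2\beta)+\kappa-5t\beta-t(\kappa-3\beta)}=3b^{-2}.\]
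Let $\rho'$ be an output of $\Phi^{\otimes r}\otimes\Psi^{\otimes r'}$, and let $R$ now be the output system of $\Psi^{\otimes r'}$, so that $\dim R\leq d^{t-1}$. Lemma \ref{lem:phi} and \eqref{eq:main-psi} give
\[D(\rho'\Vert\tau)=D(\rho'\Vert\tau\otimes\rho'_R)+D(\rho'_R\Vert\tau)\leq r\log(1+3b^{-2})+r'\delta\leq(r+r')\delta.\]
Together with Lemma \ref{lem:rank}, this proves \eqref{eq:main-phi}.
\end{proof}

\subsection{Application to entropies and capacities}

From now on we fix, for each large $m$, matrices $T_v$ for which the conclusion of Theorem \ref{thm:main} holds. Taking $r'=0$ and letting $r\to\infty$, we find
\begin{equation}\label{eq:single}
H_{\reg}(\Phi)\geq\log k-\delta,\qquad H_{\reg}(\Psi)\geq\log d-\delta,\qquad C(\Phi)\leq\delta,\qquad C(\Psi)\leq\delta.
\end{equation}
The entropy bounds extend to $p<1$ by monotonicity. To go beyond $p=1$ we use a continuity statement. Its proof follows the polynomial method behind the recent strong converse theorems \cite{CT,BT}, and we claim no novelty for it.

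\begin{proposition}\label{prop:continuity}
For every channel $\Lambda$, $\lim_{p\downarrow1}H^p_{\reg}(\Lambda)=H_{\reg}(\Lambda)$.
\end{proposition}

\begin{proof}
By \cite{BCWZ}, there is an absolute constant $c_0$ with the following property: for $0<\e\leq1/2$, some real multilinear polynomial of degree at most $c_0\sqrt{r\log(1/\e)}$ is within $\e$ of $x_1\cdots x_r$ on $\{0,1\}^r$.

Let $k_0\geq2$ be the output dimension of $\Lambda$, and $P$ the projection onto the range of a Stinespring isometry. Fix $p>1$ such that $\theta=2c_0\sqrt{(p-1)\log k_0}\leq1/2$. Choose a unit vector in the range of $P^{\otimes r}$ which attains $H^p_{\min}(\Lambda^{\otimes r})$. Let $\lambda_i$ be the eigenvalues of its marginal, and $\Gamma=\sum_i\lambda_i^p\geq k_0^{-(p-1)r}$. The $\lambda_i$ with $\lambda_i^{p-1}\geq\Gamma/2$ have sum at least $\Gamma/2$, and their number is at most $(2/\Gamma)^{1/(p-1)}$. Truncating to these terms gives a unit vector $\phi$, of at most this Schmidt rank, with $\Vert P^{\otimes r}\phi\Vert\geq\Gamma/2$.

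Take $\e=\Gamma/r$, and evaluate the polynomial at the $r$ commuting copies of $P$. For large $r$ its degree is at most $\theta r$. The resulting operator $F$ satisfies $\Vert F-P^{\otimes r}\Vert\leq\e$. Since $P$ is a sum of $k_0^2$ product operators, $F$ multiplies Schmidt ranks by at most
\[\sum_{i\leq\theta r}\binom rik_0^{2i}\leq2^{r(h(\theta)+2\theta\log k_0)}.\]
After normalization, $F\phi$ and $P^{\otimes r}\phi$ are at distance at most $4/r$. By \eqref{eq:afw} with $R$ trivial, the entropies of their marginals differ by $O(1)$ as $r\to\infty$. Hence
\[H_{\min}(\Lambda^{\otimes r})\leq H^p_{\min}(\Lambda^{\otimes r})+r\big(h(\theta)+2\theta\log k_0\big)+O(1).\]
Divide by $r$, let $r\to\infty$, and then let $p\downarrow1$. The opposite inequality is monotonicity in $p$.
\end{proof}

\section{Counterexamples for the regularized quantities}\label{sec:cex}

\subsection{The effect of a Bell state}

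In the Haar model, a Bell input produces one large output eigenvalue \cite{HW,CN}. In the present model it produces a noiseless channel.

\begin{theorem}\label{thm:bell}
Let $\Omega$ be the standard maximally entangled vector of $A'\otimes A^{\otimes t}$. There is a channel $\mathcal D$ such that, for every state $\rho$ on the $q$ qubits of $M$,
\[\mathcal D\circ(\Phi\otimes\Psi^{\otimes t})\big(\rho\otimes\proj\Omega\big)=\rho .\]
\end{theorem}

\begin{proof}
The flags are classical and belong to the output, so it suffices to decode for each of their values. Fix $f$ and the flags $(l_i,v_i)$ of the $t$ copies of $\Psi$. Let $\mathcal N$ be the resulting channel from $M$ to $A'\otimes M\otimes B^{\otimes t}$.

The indices $\alpha_i=(i,l_i,v_i)$ are distinct. Hence, for $e\in\Ph_M$, there is a unique $x$ supported in $\{\alpha_1,\dots,\alpha_t\}$ with $\Theta x=G_0e$. Put
\[w_i=G_{\alpha_i}x_{\alpha_i},\qquad u=\sum_i\iota_{\alpha_i}w_i,\qquad U_e=\sigma_u\otimes\sigma_e\otimes\sigma_{w_1}\otimes\cdots\otimes\sigma_{w_t}.\]
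Since $(u,e)\in V_f$, the map $\mathcal E_{V_f}$ fixes $\sigma_u\otimes\sigma_e$. By \eqref{eq:adjoint}, the operator $\bigotimes_i\sigma_{w_i}$ pulls back to $\sigma_u$ on $A^{\otimes t}$, up to a phase. As $\sigma_u$ is real orthogonal,
\[\mathcal N^*(U_e)\doteq\langle\Omega|\sigma_u\otimes\sigma_u|\Omega\rangle\,\sigma_e=\sigma_e .\]
The vectors $u$ and $w_i$ depend $\F_2$-linearly on $e$. Therefore the $U_e$ span a unital $*$-algebra $\mathcal A$, of dimension at most $4^q$. The unital completely positive map $\mathcal N^*$ sends each unitary $U_e$ to a unitary, so $\mathcal A$ lies in its multiplicative domain. Thus $\mathcal N^*$ restricts to a $*$-homomorphism from $\mathcal A$ onto the matrix algebra of $M$, which is bijective by a dimension count. Its inverse is a unital $*$-homomorphism, hence the adjoint of a channel $\mathcal D$, and $\mathcal D\circ\mathcal N=\id$.
\end{proof}

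\subsection{Violations of maximal size}

In this subsection $t=1$, so that
\[\log d=m^2+O(m\log m),\qquad\log d-q=7\beta=O(m\log m).\]

\begin{proof}[Proof of Theorems \ref{thm:intro} and \ref{thm:capacity}]
Theorem \ref{thm:intro} follows from Theorems \ref{thm:main} and \ref{thm:bell} on taking $m$ large. By Theorem \ref{thm:bell} and \eqref{eq:single},
\[C(\Phi\otimes\Psi)-C(\Phi)-C(\Psi)\geq q-2\delta .\]
Given any large dimension $d'$, choose the largest $m$ for which $d\leq d'$, and embed the output of $\Psi$ in $\mathbb C^{d'}$. The capacities do not change, and $\log d'=m^2+O(m\log m)$. This proves the lower bound in Theorem \ref{thm:capacity}. The upper bound follows from Proposition \ref{prop:upper}.
\end{proof}

In \cite[Section 5.3]{CN} it is shown that, for $p>1$, a second channel may add almost nothing to the minimum output entropy. Here is the regularized counterpart, for a range of orders which includes $p=1$. For the endpoint $p=0$, compare the zero-error superactivation of \cite{CCH}.

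\begin{corollary}\label{cor:renyi}
Let $\e>0$. For every large enough $m$ there is $p_0>1$ such that, for all $0\leq p\leq p_0$,
\[H^p_{\reg}(\Psi)\geq\log d-\e,\qquad H^p_{\reg}(\Phi\otimes\Psi)\leq H^p_{\reg}(\Phi)+\e\,H^p_{\reg}(\Psi).\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:bell}, $\Phi\otimes\Psi$ has $2^q$ outputs with orthogonal supports. One of them has rank at most $2^{-q}kd$. Hence, for all $p\geq0$,
\begin{equation}\label{eq:joint}
H^p_{\min}(\Phi\otimes\Psi)\leq\log k+7\beta .
\end{equation}
By \eqref{eq:single} and Proposition \ref{prop:continuity}, there is $p_0>1$ such that $H^p_{\reg}(\Phi)\geq\log k-2\delta$ and $H^p_{\reg}(\Psi)\geq\log d-2\delta$ for all $p\leq p_0$. Finally, $\beta=o(\log d)$ and $\delta\to0$.
\end{proof}

The entanglement of formation $E_F$ of a bipartite state is the least average entanglement entropy of a decomposition into pure states. The entanglement cost is $E_C(\rho)=\lim_r\frac1rE_F(\rho^{\otimes r})\leq E_F(\rho)$ \cite{HHT}. We pass from channels to states as in \cite{MSW}.

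\begin{corollary}\label{cor:cost}
For every $\e>0$ there are finite dimensional bipartite states $\rho_1,\rho_2$ such that
\[E_C(\rho_2)\geq1/\e,\qquad E_C(\rho_1\otimes\rho_2)\leq E_C(\rho_1)+\e\,E_C(\rho_2).\]
\end{corollary}

\begin{proof}
Let $\rho_1$ and $\rho_2$ be the images of $\tau$ under Stinespring isometries of $\Phi$ and $\Psi$. Every vector in the support of $\rho_1^{\otimes r}$ purifies an output of $\Phi^{\otimes r}$. So $E_C(\rho_1)\geq\log k-\delta$ by \eqref{eq:single}, and likewise $E_C(\rho_2)\geq\log d-\delta$.

Conjugating the input of either channel by a Weyl operator conjugates its output by a Weyl operator which depends on the flag. This is clear for $\Phi$, and follows from \eqref{eq:adjoint} for $\Psi$. Therefore the Weyl orbit of an optimal pure input of $\Phi\otimes\Psi$ consists of optimal inputs. Its average is $\tau$, so it gives a decomposition of $\rho_1\otimes\rho_2$. By \eqref{eq:joint}, $E_F(\rho_1\otimes\rho_2)\leq\log k+7\beta$. Now take $m$ large.
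\end{proof}

\begin{remark}
Fix a large $m$. The channels $\Phi^{\otimes r}$ and $\Psi^{\otimes r}$ violate the additivity of $\chi$ and of $C$ by at least $r(q-2\delta)$. This gap is linear in the total number of input and output qubits, a scaling left open in \cite[Section 1]{Wang}.
\end{remark}

\begin{remark}
Randomness is needed only for the optimal constant. Take $T_v=I$ for all $v$. For nonempty $S\subset\V$, the form on $W_S$ is a nondegenerate form plus a form of rank at most $\dim\Ph_K=16\kappa$, and it is nondegenerate on each $\im\iota_v$. So $n(W_S)\geq\kappa\max(1,|S|-8)\geq\kappa|S|/9$. With $g=\lfloor\kappa/9\rfloor-3\beta$ and $q=g-2\beta$, we again have $Z\leq3$ and $\eta\leq3b^{-2}$. This gives an explicit pair which satisfies \eqref{eq:single} and transmits $(1/9-o(1))\log d$ qubits.
\end{remark}

\subsection{The case $t>1$}

Channels whose capacity is not attained at any finite block length were recently constructed in \cite{Signals}. The next corollary shows that a prescribed block length can miss essentially all of the capacity. For the quantum capacity, a result of this type is due to Cubitt et al.\ \cite{Cubitt}.

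\begin{corollary}\label{cor:letters}
For every $t\geq1$ and $\e>0$ there is a channel $\Lambda$ such that
\[\chi(\Lambda^{\otimes t})\leq\e,\qquad C(\Lambda)\geq\frac{\chi(\Lambda^{\otimes(t+1)})}{t+1}\geq\frac1\e .\]
\end{corollary}

\begin{proof}
Let $\Lambda$ receive the input systems of both $\Phi$ and $\Psi$. It tosses a fair coin, applies the corresponding channel, discards the other input, and reveals the coin. For any ensemble, the Holevo quantity of a tensor power of $\Lambda$ is the average over the coins of the conditional Holevo quantities.

Given the coins, $\Lambda^{\otimes t}$ acts either as $\Psi^{\otimes t}$ or as $\Phi^{\otimes r}\otimes\Psi^{\otimes(t-r)}$ with $r\geq1$. So $\chi(\Lambda^{\otimes t})\leq t\delta$ by Theorem \ref{thm:main}. With probability $2^{-t-1}$, the channel $\Lambda^{\otimes(t+1)}$ acts as $\Phi\otimes\Psi^{\otimes t}$. So $\chi(\Lambda^{\otimes(t+1)})\geq2^{-t-1}q$ by Theorem \ref{thm:bell}. Now let $m\to\infty$.
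\end{proof}

Since $\Lambda$ is the average of two channels of capacity at most $\delta$, the classical capacity is not a convex function of the channel.

Three questions are not settled here. Our violation is optimal in terms of the smaller output dimension, but $k$ is much larger than $d$, and we do not know whether a gap $(1-o(1))\log d$ is possible with $k=d$. The number $p_0$ in Corollary \ref{cor:renyi} depends on the channels, and our argument does not reach all $p>1$. Lastly, the proof uses the structure of our model, and it does not decide whether the Haar distributed channels of \cite{CN} violate the additivity of the classical capacity.

\end{document}
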